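\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\vv}{\mathsf{v}}
\newcommand{\e}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\begin{document}

\title[Monotone ancient solutions to the Allen-Cahn equation]{Classification of monotone ancient solutions to the Allen-Cahn equation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all solutions of
$$u_t=\Delta u+u(1-u^2),\qquad (x,y,t)\in\R^2\times\R,$$
that increase in time and tend to $-1$ as $t\to-\infty$. No symmetry, convexity or energy bound is assumed. Apart from the shrinking circle, each of them has, in suitable coordinates, two transition layers
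$$y\approx\pm\tfrac1{2\sqrt2}\log\big(48(px-t)\big)\quad\hbox{as }t\to-\infty .$$
On either side the layers may be joined by a grim reaper, at distance about $\sqrt2\pi|t|/\log|t|$ from the origin. The number $p$ and the offsets of the two ends can be prescribed arbitrarily, and they determine the solution. In particular the Angenent oval is replaced by a two-parameter family of ancient ovals, which in general have only one axis of symmetry.
\end{abstract}

\maketitle

\section{Introduction and statement of the main result}

The Allen-Cahn equation \cite{AC}
\begin{equation}\label{ac}
u_t=\Delta u+f(u),\qquad f(u)=u(1-u^2)=-W'(u),\qquad W(u)=\tfrac14(1-u^2)^2,
\end{equation}
describes the competition between the phases $u=\pm1$. Across an interface a solution looks like
$$w(z)=\tanh(z/\sqrt2),$$
and at large scales the interface moves by mean curvature \cite{Il}. Unlike the sheets of a mean curvature flow, neighboring interfaces attract each other. The force is exponentially weak, but for an ancient solution it has acted during an infinite time.

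We determine here how this force changes the basic classification theorem for ancient flows. The convex ancient curve shortening flows are the lines, the circles, the grim reapers and the Angenent ovals \cite{DHS,XJW,BLT}. We consider solutions $u:\R^2\times\R\to(-1,1)$ of \eqref{ac} such that
\begin{equation}\label{mono}
u_t>0,\qquad \lim_{t\to-\infty}u(P,t)=-1\quad\hbox{for every }P=(x,y),
\end{equation}
and call them \emph{monotone transitions}. These are hypotheses of De Giorgi type, with time as the direction of monotonicity. Some condition at $t=-\infty$ is needed, since an infinite-dimensional family of increasing solutions emanates from $u\equiv0$ \cite{HN}. We write $\Omega_t=\{u(\cdot,t)<0\}$.

Three kinds of examples are known. The first is radial, with $\Omega_t$ close to the disc of radius $\sqrt{2|t|}$ \cite{DG2}. The other two have a pair of almost parallel interfaces $y=\xi_1<\xi_2$, driven at main order by the Toda system
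\begin{equation}\label{toda}
\partial_t\xi_j-\partial_x^2\xi_j=(-1)^{j+1}\beta e^{-\sqrt2(\xi_2-\xi_1)},\qquad\beta=12\sqrt2 .
\end{equation}
One is the two-layer solution $V_0(y,t)$ of Chen, Guo and Ninomiya \cite{CGN}, the first of the multiple-layer solutions of del Pino and Gkikas \cite{DG1}. The other is the traveling wave of Chen, Guo, Hamel, Ninomiya and Roquejoffre \cite{CGHNR}, which exists for every speed. Thus for each $p\in\R$ we may fix a monotone transition $V_p$ that is even in $y$ and depends only on $y$ and
$$s=px-t .$$
We choose $V_{-p}(x,y,t)=V_p(-x,y,t)$. For $p\neq0$ the velocity of the wave is $1/p$.

Earlier rigidity results concern these examples one at a time. The one-dimensional problem is treated in \cite{CGN,GZ}. Gui \cite{Gui} proved that monotone traveling waves in the plane are even. Symmetry and uniqueness of waves are also the subject of the preprint \cite{TW}, and we claim no novelty for that special case. K.~Wang and L.~Wang \cite{WW} recently showed that an entire solution whose blow-down is a shrinking sphere of multiplicity one is the solution of \cite{DG2}, up to sign and translations. The interaction of layers becomes decisive in the case left over, where the blow-down is a line of multiplicity two. The following theorem gives the complete list.

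\begin{theorem}\label{main}
There are monotone transitions $U[p,a_-,a_+]$, with $p\in\R$ and $a_\pm\in\R\cup\{\infty\}$, having the following properties.
\begin{itemize}
\item[(i)] Up to a rigid motion and a time translation, every monotone transition is either the radial one or one of the $U[p,a_-,a_+]$.
\item[(ii)] $U[p,\infty,\infty]=V_p$. Each $U[p,a_-,a_+]$ is even in $y$, and as $t\to-\infty$ it differs from $V_p$ by $O(e^{-|t|^\delta})$ in $\{|x|\le|t|/\log|t|\}$, for some $\delta>0$.
\item[(iii)] If $a_+<\infty$, then $\Omega_t$ ends on the right at a point $(X(t),0)$ with
$$X(t)\sim\frac{\sqrt2\,\pi|t|}{\log|t|},\qquad \frac{2\sqrt2}{\log|t|}\big(\Omega_t-(X(t),0)\big)\to\Big\{|y|<1,\ x<\frac2\pi\log\cos\frac{\pi y}2\Big\}.$$
Adding $b$ to $a_+$ moves this point outwards by $b+o(1)$. The same holds for $a_-$ on the left.
\item[(iv)] Two members of the family are congruent if and only if their parameters are related by the maps $(p,a_-,a_+)\mapsto(p,a_--b,a_++b)$ and $(p,a_-,a_+)\mapsto(-p,a_+,a_-)$.
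\end{itemize}
\end{theorem}

As far as we know, all members with a finite $a_\pm$ are new. Up to congruence they are:
\begin{itemize}
\item the half-infinite solutions $U[p,0,\infty]$, $p\ge0$;
\item the solutions $U[p,\infty,0]$, $p>0$, for which $\Omega_t$ is bounded and one end moves with asymptotically constant speed;
\item the ovals $U[p,a,a]$, $p\ge0$, $a\in\R$, which have a second axis of symmetry only when $p=0$.
\end{itemize}

In Sections 2 and 3 we obtain curvature estimates and derive \eqref{toda}. We use one-sided minimization as in White \cite{Wh}, and a reduction in the spirit of Wang and Wei \cite{WWei}. In Section 4 we prove a Liouville theorem for \eqref{toda}, related to that of Merle and Zaag \cite{MZ}, which produces the number $p$. Section 5 produces $a_\pm$, and Section 6 concludes the proof. Uniqueness in the radial case is quoted from \cite{WW}.

\section{The first approximation}

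We show here that at large scales $\Omega_t$ behaves like a convex ancient curve shortening flow. Zeros of $u$ are called nodal points, and a \emph{layer} is a function $w(e\cdot P-b)$ with $|e|=1$.

Let $\M$ be the class of solutions with $|u|\le1$ on $\R^2\times(t_*,\infty)$, $t_*\ge-\infty$, such that at every time:
\begin{itemize}
\item[(M1)] $u_t\ge0$ and $|\nabla u|^2\le2W(u)$. The latter says that $w^{-1}(u)$ is $1$-Lipschitz in space.
\item[(M2)] If $G$ is bounded and open, $v\in C(\overline G)$, $v>-1$, $\Delta v+f(v)\le0$ in $G$ and $v>u$ on $\partial G$, then $v\ge u$ in $G$.
\item[(M3)] The energy $\int\frac12|\nabla u|^2+W(u)$ does not decrease when a nonnegative function of compact support is subtracted from $u$.
\end{itemize}
This class is closed under locally uniform limits. By (M3), the energy in a disc of radius $R$ is at most $CR$. A stationary member is stable, because the second variation takes the same value at $\varphi$ and $|\varphi|$. It is therefore $\pm1$ or a layer \cite{GG,AmC}.

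Let $u_n\in\M$ and $R_n\to\infty$, with $t_{*,n}/R_n^2\to-\infty$. Along a subsequence, the sets where $u_n(R_nP,R_n^2t)$ is $\le0$ and $\ge0$ converge in the local Hausdorff sense to closed sets $\K$ and $\R^3\setminus\Oo$. We call $(\K,\Oo)$ a \emph{blow-down}, and denote its time slices by $\K_t$, $\Oo_t$.

\begin{proposition}\label{blow}
Every blow-down is of one of two types.
\begin{itemize}
\item[(a)] $\K=\overline\Oo$, and $\Oo_t$ is the empty set, the plane, a static half-plane or strip, or the convex region bounded by a shrinking circle, an Angenent oval or a grim reaper.
\item[(b)] $\Oo=\emptyset$ and $\K=L\times\{t\le t_1\}$, where $L$ is a line and $t_1\le\infty$.
\end{itemize}
The limit interface has multiplicity one in (a) and two in (b).
\end{proposition}

The proof requires two lemmas.

\begin{lemma}\label{member}
Monotone transitions belong to $\M$. So does any solution whose datum at $t=t_*$ is a supremum of layers and of time slices of monotone transitions.
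\end{lemma}

\begin{proof}
Where $\nabla u\ne0$, Modica's function \cite{Mo} $Q=\frac12|\nabla u|^2-W(u)$ satisfies
$$Q_t-\Delta Q=W'(u)^2-|D^2u|^2\le-2W'(u)|\nabla u|^{-2}\nabla u\cdot\nabla Q .$$
If $u$ is entire and $\sup Q>0$, a limit of translates attains the supremum. Then $Q$ is a positive constant on a time slice, which is impossible for a bounded function. For the Cauchy problem the inequality $Q\le0$ is preserved \cite[\S4]{Il}, and $u_t\ge0$ because the datum is a subsolution.

Property (M2) holds even if only $v\ge u$ on $\partial G$. For a monotone transition this follows by parabolic comparison from a very negative time, and for a layer by sliding. It passes to suprema, and then to later times by comparison. Finally, let $v$ minimize the energy in a disc among functions below $u$ with the same boundary values. It solves the stationary equation in $G=\{v<u\}$, so $G$ is empty. This is (M3).
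\end{proof}

For instance, take the data $w(|P|-n)$ or $w(|y|-n)$, translate time so that $u(0,0)=0$, and let $n\to\infty$. As $t\to-\infty$ the limit tends to a symmetric stationary member of $\M$ which is nonpositive at the origin, that is, to $-1$. This yields a radial monotone transition, and also $V_0$.

For $\Phi=1+w(z_1)+w(z_2)$ with $z_1+z_2$ very negative, put $b_j=1+w(z_j)$. Then
\begin{gather}
I:=f(\Phi)-f(w(z_1))-f(w(z_2))=3b_1b_2(2-b_1-b_2)=O(e^{\sqrt2(z_1+z_2)}),\label{I}\\
-f'(\Phi+h)\ge1-C\big(w'(z_1)+w'(z_2)\big)\quad\hbox{for small }h.\label{gain}
\end{gather}

\begin{lemma}\label{seg}
Let $u\in\M$.
\begin{itemize}
\item[(a)] At Euclidean distance $r\ge1$ from $\{u=0\}\cup\{t=t_*\}$, the function $1-|u|$ and the derivatives of $u$ are $O(e^{-cr})$. Also $1+u(P,t)\le Ce^{-cr}$ if $B_r(P)\subset\Omega_t$.
\item[(b)] If $1+u(\cdot,t)\le\delta$ at the ends of a segment of length at most $c/\delta$, then $1+u(\cdot,t)\le C\delta$ on the segment.
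\end{itemize}
\end{lemma}

\begin{proof}
An entire member of $\M$ that does not change sign has the same limit $\pm1$ as $t\to\pm\infty$, so it is constant. By compactness $|u|\ge0.9$ for large $r$, and exponential barriers give the first claim. For the second, use in (M2) the negative solution of the Dirichlet problem in a disc.

In (b) let the ends be $(\pm L,0)$, and let $\delta=1+w(-\rho)$ be small. By (M1), $u(\pm L,y,t)\le w(|y|-\rho)$. Set
$$v=1+w(y-\xi)+w(-y-\xi)+A\delta^2,\qquad\xi=\rho-1+A^2\delta^2x^2,$$
where $A$ is large and $A\delta L\le1/3$. From \eqref{I}, \eqref{gain} and $|w''|\le\sqrt2w'$ we get
$$-\Delta v-f(v)\ge(A^2-CA)\delta^2\big(w'(y-\xi)+w'(-y-\xi)\big)+(A-C)\delta^2>0 .$$
Moreover $v>u$ for $|x|=L$ and for large $|y|$. Now apply (M2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{blow}]
We use the following facts from \cite{Il,To}, and from \cite{TT} for the parity. Their proofs are local and need only the energy bound. The normalized energy measures converge to an integral Brakke flow $\mu_t$, whose space-time support is the limit $\K\setminus\Oo$ of the nodal sets. For a.e.\ $t$ the varifold $\mu_t$ has curvature in $L^2_{loc}$, and its multiplicity is odd on the boundary of the limit phase $\Oo_t$ and even elsewhere. We consider only such times.

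By Lemma \ref{seg}, $\Oo_t$ is convex. Let $G$ be a bounded open polygon. Comparing $u_n$ in (M3) with its minimum with the standard transition profile around $G$ gives
\begin{equation}\label{one}
\mu_t(G)\le\mathcal H^1(\partial G\setminus\Oo_t).
\end{equation}
A tangent cone of $\mu_t$ is a balanced union of rays and inherits \eqref{one}. Its rays have multiplicity at least two unless they bound the negative sector. A positive sector of angle less than $\pi$ would violate \eqref{one}, with $G$ a slightly enlarged isosceles triangle spanned by its sides. Thin rectangles show that the multiplicity of a ray is at most the number of its positive sides. Hence the cone is a simple line bounding a negative half-plane, or a double line. (A similar count of rays appears in \cite{TW}.)

It follows that $\mu_t$ is the sum of $\partial\Oo_t$ and twice a closed set $\Sigma_t$ disjoint from $\overline{\Oo_t}$. By Allard's theorem $\Sigma_t$ is a $C^1$ curve. Applying \eqref{one} around the region between an arc and its chord, we see that $\Sigma_t$ is a union of lines.

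A tangent flow of $\mu_t$ at $t=-\infty$ is again a blow-down, and it is self-similar. Its components are lines through the origin or the shrinking circle. Any two of these meet, so there is at most one. By Huisken's monotonicity formula, all Gaussian integrals of $\mu_t$ are then at most $2$. So if $\Sigma_t\neq\emptyset$, it is a single line and $\Oo_t=\emptyset$.

Monotonicity in time and the avoidance principle give $\K_{t'}\subset\Oo_t\cup\operatorname{spt}\mu_t\subset\K_t$ for $t<t'$. Suppose that $\Sigma_t=L$ at some time. A nonempty negative phase at an earlier time would have $L$ in its closure. It would thus contain a strip, and strips persist by avoidance. Hence we are in case (b). Otherwise $\K=\overline\Oo$, and the convex curves $\partial\Oo_t$ obey the avoidance principle from both sides. They form a viscosity solution, hence a smooth solution, of curve shortening flow. Now (a) follows from \cite[Theorem 1.1]{BLT}.
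\end{proof}

We next measure how fast the negative phase disappears near a nodal point $(P,t)$. Call $r$ \emph{good} if $u(\cdot,t+r^2)>0$ on $\overline{B_r(P)}$. Let $\varrho(P,t)\le\infty$ be the infimum of the good radii $r\ge r_0$, where $r_0$ is a constant fixed in the next proof. Note that every non-static blow-down has $\K_{k^2}\cap\overline{B_k}=\emptyset$ for large $k$.

\begin{lemma}\label{clear}
For each $\eta>0$ there is $K$ with the following property. If $u(P,t)=0$, $\rho\ge K\varrho(P,t)$ and $t-t_*\ge K\rho^2$, then $u(\cdot,t+\eta\rho^2)>0$ in $B_\rho(P)$.
\end{lemma}

\begin{proof}
A blow-down along good radii has $0\in\K_0$ and $0\notin\K_2$, so it is not static. By compactness there is $r_0$ such that each good $r\ge r_0$ with $t-t_*\ge r_0r^2$ is followed by a good radius in $[2r,r_0r]$. Now blow down along a sequence of counterexamples with $K\to\infty$. We get $0\in\K_0$ and $\operatorname{dist}(0,\K_t)\ge c\sqrt t$ for small $t>0$. By Proposition \ref{blow}, $\K_t=\emptyset$ for all $t>0$, a contradiction.
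\end{proof}

In particular, for two nodal points,
\begin{equation}\label{comp}
\varrho(P,t)\le C\big(\varrho(P',t')+|P-P'|+|t-t'|^{1/2}\big),
\end{equation}
as long as the right side is at most $c\sqrt{t-t_*}$.

\begin{lemma}\label{unit}
(a) If $u\in\M$ is entire and not stationary, then $u\to1$ as $t\to+\infty$. Its blow-downs about a fixed point are either all circles or all double lines.

(b) If $u_n\in\M$, $u_n(0,0)=0$, $\varrho_n(0,0)\to\infty$ and $t_{*,n}\to-\infty$, then every limit of $u_n$ is a layer.
\end{lemma}

\begin{proof}
By Ilmanen's monotonicity formula the blow-downs in (a) are self-similar, and their Gaussian density is the entropy of $u$. An entire solution of entropy one is a layer. For both facts see \cite{NW} and \cite[Theorems 2.6 and 2.8]{WW}. This leaves circles and double lines. So $\Omega_t$ contains no half-plane, and $u(\cdot,+\infty)=1$.

Suppose that a limit $u$ in (b) is not stationary, so that $u_t>0$. Let $t_r\geq 0$ be the time at which $u$ becomes nonnegative on $\overline{B_r}$, and let $P_r\in\overline{B_r}$ be a zero at that time. Blow down about $(0,t_r)$ at scale $r\to\infty$. For positive times the limit lies in a line through the origin and misses $B_1$, so it is empty. Thus a large $r$ is good at $(P_r,t_r)$, and also at nearby nodal points of $u_n$. By \eqref{comp}, $\varrho_n(0,0)$ is bounded, a contradiction.
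\end{proof}

We call a monotone transition \emph{collapsed} if its blow-downs about a fixed point are double lines.

\section{The linear problem and the law of motion}

At a nodal point with $\nabla u\ne0$ we set
$$\nu=\nabla u/|\nabla u|,\qquad\kappa=\operatorname{div}\nu,\qquad\vv=u_t/|\nabla u|\ge0 .$$
We let $d\le\infty$ be the distance to the next zero of $u(\cdot,t)$ in the direction $-\nu$. This section leads to the following estimate.

\begin{proposition}\label{reg}
There is $C$ such that, for $u\in\M$ and $R\ge C$, at every nodal point with $\varrho\ge R$ and $t-t_*\ge R^2$ we have $\nabla u\neq0$ and
\begin{equation}\label{curv}
|\kappa|+\vv+e^{-d/\sqrt2}\le C/R .
\end{equation}
\end{proposition}

\begin{notation}
We write $F=\tO(G)$ if $|F|\le C_\gamma R^\gamma G$ for every $\gamma>0$, where $R$ is the large parameter in use. Solutions and their regular nodal graphs have bounded derivatives of all orders. So, by interpolation, a bound $\tO(R^{-a})$ on a unit ball for a smooth expression in them also holds for its derivatives. We use this freely.
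\end{notation}

Let $\e$ be small and $N=\log^2\e$; any fixed multiple of $N$ would serve as well. For $d\le3N$ with $e^{-\sqrt2d}\le\e$ we put
$$\Phi_0=1+w(y)+w(-y-d),\qquad e_1=w'(y),\qquad e_2=w'(y+d),$$
$$Q_r=\{|x|,|t|\le rN,\ -d-rN\le y\le rN\}.$$
We include the case of one layer, where $\Phi_0=w(y)$, $e_2$ is absent, and $|y|\le rN$ in $Q_r$.

\begin{lemma}\label{lin}
Let $\e^{10}\le\lambda\le1$ and $\e\le\e'\le1$.

(a) Let $u=\Phi_0+o(1)$ solve \eqref{ac} in $Q_2$, and let $b=f'(u)+o(1)$. If $|h|\le C$ and $|h_t-\Delta h-bh|\le\lambda$ in $Q_2$, and $|h|\le\lambda$ on $\{u=0\}$, then $|h|\le C\lambda$ in $Q_1$.

(b) Suppose that in $Q_1$
$$|h|+|J(y)|\le\lambda,\qquad|h_t-\Delta h-f'(\Phi_0)h-J(y)|\le\lambda\e',$$
and that $h=O(e^{-cN})$ within $N/2$ of the top and bottom of $Q_1$. Then for $|x|,|t|\le1$
$$h=\sum_ja_j(x,t)e_j+\chi(y)+\tO(\lambda\e'),\qquad(\partial_t-\partial_x^2)a_j=\frac{\int Je_j}{\int (w')^2},$$
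where $a_j=\tO(\lambda)$, and $\chi=0$ if $J=0$.
\end{lemma}

\begin{proof}
(a) Let $G=|u|+\delta(1-2u^2)$. Off the nodal set,
$$(\partial_t-\Delta-f'(u))G=2|u|^3+\delta\big(4|\nabla u|^2-4uf(u)-f'(u)(1-2u^2)\big).$$
The bracket is close to $1$ where $u$ is small. So for a small fixed $\delta$, both $G$ and this expression are bounded below by a positive constant. Apply the maximum principle to $h/G$ in each nodal domain. The boundary of $Q_2$ contributes $O(e^{-cN})$.

(b) Cut off $h$ and $J$ near the top and bottom. Let $\mathcal L=-\partial_y^2-f'(\Phi_0)$, and let $\Pi$ be the orthogonal projection of $L^2(dy)$ onto the span of the $e_j$. We have $\int e_1e_2=\tO(\e)$ and $\|\mathcal L\Pi\|=\tO(\e)$. Also $\mathcal L\ge c$ on the kernel of $\Pi$, by the spectral gap for $w$ (see \cite[\S3]{DG1}) and a partition of unity.

Applying $\Pi$ gives the equations for $a_j$ with errors $\tO(\lambda\e')$, which we remove by changing $a_j$ by that amount. Let $\chi\in\ker\Pi$ solve $(1-\Pi)(\mathcal L\chi-J)=0$. Then $n=\|(1-\Pi)h-\chi\|^2_{L^2(dy)}$ satisfies $n_t-n_{xx}+cn\le\tO(\lambda^2\e'^2)$. The maximum principle and local estimates conclude the proof.
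\end{proof}

We will use the following consequence of Proposition \ref{blow}:
\begin{equation}\label{nostrip}
\hbox{two almost parallel, almost static sheets cannot bound a wide strip of }\{u>0\}.
\end{equation}
Indeed, the blow-down at the scale of the width would not be convex.

\begin{lemma}\label{law}
Let $u\in\M$ with $t_*\le-\e^{-1/2}$, and let the origin be a nodal point with $\nu=(0,1)$. Assume that $\varrho\ge\e^{-1/4}$ and $|\kappa|+\vv+e^{-\sqrt2d}\le\e$ at all nodal points within distance $\e^{-1/4}$.

If $d\le3N$, let $z_2$ be the signed distance to the tangent line at $(0,-d)$, let $\alpha$ be the angle of that line with the $x$-axis, and put $\Phi=1+w(y)+w(z_2)$. Otherwise put $\alpha=0$ and $\Phi=w(y)$. Then $u-\Phi=\tO(\e)$ in $Q_1$, and at the origin
\begin{equation}\label{vk}
\vv=\kappa+\beta e^{-\sqrt2d}+\tO(\e^2+\e\alpha).
\end{equation}
If $d>3N$, then also $u(0,y,0)=w(y)+\tO(\e^2)$ for $|y|\le N$.
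\end{lemma}

\begin{proof}
Each sheet that comes within $10N$ of the origin is $\tO(\e)$-close there to a static line. The sheets are disjoint, so these lines have slope $\tO(\e^{1/4})$. They are far apart by Lemma \ref{unit}(b), and there are at most two by \eqref{nostrip}. Lemmas \ref{seg}(a) and \ref{unit}(b) give $u=\Phi_0+o(1)$.

The function $h=u-\Phi$ solves $h_t-\Delta h=f(\Phi+h)-f(\Phi)+I$, so $h=\tO(\e)$ by Lemma \ref{lin}(a). Then part (b) applies with $\lambda=\tO(\e)$, $\e'=\tO(\e+\alpha)$, and $J$ the interaction \eqref{I} of $\Phi_0$. We compute
$$\int Je_1=6e^{-\sqrt2d}\int_{-1}^1(1-w)^2\,dw+\tO(\e^2)=\beta e^{-\sqrt2d}\int(w')^2+\tO(\e^2).$$
The nodal graph through the origin is $\xi=-a_1+\mathrm{const}+\tO(\e^2+\e\alpha)$. Since $\vv=-\xi_t$ and $\kappa=-\xi_{xx}$ at the origin, interpolation gives \eqref{vk}. If $d>3N$, then $\chi=0$ and $h$ vanishes at the origin, which gives the last claim.
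\end{proof}

\begin{lemma}\label{flat}
Let $u\in\M$. Suppose that $\varrho\ge cR$ and \eqref{curv} hold at the nodal points of a parabolic cylinder of size $R$. Then the following holds in smaller concentric cylinders.

(a) $\vv-\kappa=\tO(R^{-2})$. The sheets, rescaled by $R$, are precompact in $C^{2,1}$. The derivatives of $\kappa$ and $\vv$ along them are $\tO(R^{-2})$.

(b) Suppose that two sheets $y=\xi_1<\xi_2$ bound a strip of $\Omega_t$, and $\xi_j=\tO(1)$. Then $\xi_{j,x}=\tO(R^{-1})$ and $\xi_{j,xx},\xi_{j,t}=\tO(R^{-2})$. Moreover \eqref{toda} holds with an error
$$\tO\big(R^{-4}+R^{-2}(|\xi_{1,x}|+|\xi_{2,x}|)\big).$$
\end{lemma}

\begin{proof}
Suppose that $\kappa\ge-\Lambda$ with $\Lambda\ge R^{-2}$. Near a point with $d\le3N$, the gap between the two sheets is positive and has second derivative at most $C\Lambda$. Hence $\alpha=\tO(\sqrt\Lambda)$. Now \eqref{vk} with $\e=C/R$ gives $\vv-\kappa=\tO(\sqrt\Lambda/R)$. Since $\vv\ge0$, this improves $\Lambda$. Starting from $\Lambda=C/R$ and iterating, we obtain $\vv-\kappa=\tO(R^{-2})$.

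Thus local graphs solve $\xi_t=\xi_{xx}/(1+\xi_x^2)+E$, where $E$ and its derivatives are $\tO(R^{-2})$. Schauder estimates at scale $R$, with a small H\"older exponent, give the other claims in (a) and the derivative bounds in (b). Finally apply Lemma \ref{law} again, with $\e=R^{\gamma-2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{reg}]
Suppose that the estimate fails along a sequence with $R\to\infty$. By \eqref{comp}, $\varrho\ge cR$ within parabolic distance $cR$. By Lemma \ref{unit}(b), the left side $\mathsf q$ of \eqref{curv} is defined there and tends to zero uniformly. The usual point selection gives a nodal point, taken as the origin, with $\mathsf q=\e$ and $\e R\to\infty$, such that $\mathsf q\le2\e$ within parabolic distance $K/\e$, where $K\to\infty$.

The blow-down at scale $1/\e$ is static, because $\e\varrho\to\infty$. By Lemma \ref{flat}(a), $|\kappa|+\vv=o(\e)$. Hence $e^{-d/\sqrt2}\sim\e$ at the origin, and two sheets $\xi_1<\xi_2$ with slopes $o(1)$ pass nearby. They satisfy $\xi_{2,xx},-\xi_{1,xx}\le\tO(\e^2)$. So at $t=0$ both are within $\tO(1)$ of one line, which we take as the $x$-axis. By monotonicity the same holds for $t\ge0$.

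By Lemma \ref{flat}(b), the function $D=\sqrt2(\xi_2-\xi_1)+\log(\e^2/48)$ satisfies, in the variables $(\e x,\e^2t)$ and for $t\ge1$,
$$D_t=D_{xx}-e^{-D}+o(1),\qquad D_t\le0,\qquad D\ge-C,\qquad D(0,t)\le C .$$
In particular $D_{xx}\le C$, so we can pass to a limit on $\R\times[1,\infty)$. As $t\to\infty$ the limit decreases to a solution of $D''=e^{-D}$, and such a solution grows linearly in both directions. Thus $D(\pm L,2)\ge cL$ for large $L$.

At that time, Lemma \ref{law} gives $1+u\le C\e e^{-cL/2}$ midway between the sheets at $x=\pm L/\e$. It also gives $1+u\ge c\e$ everywhere between them at $x=0$. For large $L$ this contradicts Lemma \ref{seg}(b).
\end{proof}

A first consequence is that a break in a thin strip spreads quickly.

\begin{lemma}\label{fast}
Let $u\in\M$, $H\ge C$ and $t-t_*\ge CH^2$. Suppose that $\Omega_t\cap\{|x-x_0|\le4H\}$ lies in $\{|y|\le H\}$ and misses the line $x=x_0$. Then $\Omega_{t+CH^2}$ misses $\{|x-x_0|\le H\}$.
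\end{lemma}

\begin{proof}
Let $P$ be a point of $\overline{\Omega_t}\cap\{|x-x_0|\le H\}$ closest to the line. If $\varrho(P,t)\gg H$, the nodal curve through $P$ has a vertical tangent and curvature $\ll1/H$, so it leaves the strip. Hence $\varrho(P,t)\le CH$, and Lemma \ref{clear} applies.
\end{proof}

\section{The nonlinear problem}

From now on $u$ is collapsed, and constants may depend on $u$. We identify the central part of $u$.

\begin{proposition}\label{back}
After a rigid motion and a time translation, there are $p\in\R$ and $\delta>0$ such that
\begin{equation}\label{bg}
|u-V_p|\le|t|^{-5/4}\qquad\hbox{for }|x|\le|t|^{1/2+\delta},\ t\le-1/\delta .
\end{equation}
\end{proposition}

When \eqref{bg} holds we say that $u$ has \emph{background} $V_p$. We write $F=O_*(|t|^a)$ if for each $\gamma>0$ there is $\delta>0$ such that $|F|\le|t|^{a+\gamma}$ in the region appearing in \eqref{bg}.

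\begin{lemma}\label{heat}
Let $\theta=O_*(|t|^a)$ and $\theta_t-\theta_{xx}=O_*(|t|^{b-1})$, with $b\le a<1$. Then $\theta-c_0-c_1x=O_*(|t|^b)$ for some constants $c_0,c_1$. The local Lipschitz constant of this difference, for the parabolic distance, is $O_*(|t|^{b-1/2})$.
\end{lemma}

\begin{proof}
Cut off $\theta$ near $|x|=|t|^{1/2+\delta}$. In a region with smaller $\delta$, the new source terms contribute less than any power of $|t|$, by the Gaussian decay of the heat kernel. Write Duhamel's integral from $t=-\infty$, after subtracting from the kernel its Taylor polynomial in $x$ at $(0,0)$ of degree $\lfloor2b\rfloor$ (none if $b<0$). The integral converges and is $O_*(|t|^b)$. What remains is an ancient caloric function of subquadratic growth, hence affine in $x$. Interior estimates give the last claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{back}]
We may assume that $u(0,0)=0$.

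\medskip\noindent\textbf{Step 1.} \emph{After a rotation, for every $\gamma>0$,}
\begin{equation}\label{slab}
\Omega_t\subset\{|y|\le C_\gamma(1+|x|+|t|)^\gamma\}.
\end{equation}
We adapt an argument of X.-J.~Wang \cite{XJW}. Fix $K$ and let $R\to\infty$. For $|P|\le KR$ and $-4R^2\le t\le-R^2$, the set $\Omega_t$ is within $o(R)$ of a line, which we take for the moment as the $x$-axis. The blow-down persists for all negative times, so $\varrho\ge cR$ there by Lemma \ref{clear}. By Proposition \ref{reg} and \eqref{nostrip}, the nodal set consists of two graphs $\xi_1<\xi_2$ of slope $o(1)$. Lemma \ref{flat}(a) gives $\xi_{2,xx},-\xi_{1,xx}\le\tO(R^{-2})$.

The gap $g=\xi_2-\xi_1$ is therefore positive and almost concave for $|x|\le KR$. So for $|x|\le R$
$$|g_x|\le\frac{Cg(0,t)}{KR}+\tO(R^{-1}),\qquad\frac d{dt}\int_{-R}^Rg=\big[\arctan\xi_{2,x}-\arctan\xi_{1,x}\big]_{-R}^R+\tO(R^{-1}).$$
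Let $b(R)\sim g(0,-R^2)$ be the length of the shortest chord of $\Omega_{-R^2}$ through the origin. Integrating in time we find $b(2R)\le(1+C/K)b(R)+\tO(1)$. As $K$ is arbitrary, $b(R)=\tO(1)$.

The one-sided bounds on $\xi_{j,xx}$ now place $\Omega_{-R^2}\cap B_R$ within $\tO(1)$ of a line through the origin. The sets $\Omega_t$ are nested, so the lines for $R$ and $2R$ form an angle $\tO(1/R)$. Hence the lines converge, and \eqref{slab} follows.

\medskip\noindent\textbf{Step 2.} \emph{The reduced system.} Define the lower semicontinuous function
$$T(x)=\inf\{t:\ u(x,\cdot,t)\ge0\}.$$
Since $T(0)\ge0$, repeated use of Lemma \ref{fast} gives
\begin{equation}\label{Tx}
T(x)\ge-C_\gamma(1+|x|)^{1+\gamma}.
\end{equation}
By Lemma \ref{clear}, $\varrho\ge c\sqrt{|t|}$ for $|x|\le|t|^{4/5}$ and large $|t|$. As above, the nodal set there consists of two graphs. Put
$$D=\sqrt2(\xi_2-\xi_1)-\log48,\qquad\zeta=\tfrac12(\xi_1+\xi_2).$$
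Proposition \ref{reg} and Lemma \ref{flat}(b) give $e^{-D}\le C/|t|$, $D=\tO(1)$ and $D_t\le0$, together with
\begin{equation}\label{red}
\begin{gathered}
D_t=D_{xx}-e^{-D}+E,\qquad\zeta_t=\zeta_{xx}+E',\\
E,E'=\tO\big(|t|^{-2}+|t|^{-1}(|D_x|+|\zeta_x|)\big)=\tO(|t|^{-3/2}).
\end{gathered}
\end{equation}

\medskip\noindent\textbf{Step 3.} \emph{$D(Rx,R^2t)-2\log R\to\log|t|$ in $C^{2,1}_{loc}(\R\times(-\infty,0))$.}

We have $D_{xx}\le e^{-D}+|E|$. Multiply by $D_x$ and integrate in the direction in which $D$ decreases. Along the way $D_x^2$ drops by at most $C/|t|$. Since $D$ is positive and $\tO(1)$, it follows that $|D_x|\le C|t|^{-1/2}$ for $|x|\le|t|^{3/4}$.

Let $g=D-\log|t|$. A bar denotes the mean against $G=(4\pi|t|)^{-1/2}e^{-x^2/4|t|}$, cut off at $|x|\sim|t|^{2/3}$. Then
\begin{equation}\label{mean}
|t|\,\bar g'=1-\overline{e^{-g}}+O(|t|^{-1/3}).
\end{equation}
The right side exceeds $1/2$ whenever $\bar g$ is large, so $\bar g$ is bounded above as $t\to-\infty$. By Schauder estimates the rescalings subconverge to elements of the class $\mathcal F$ of solutions of $D_t=D_{xx}-e^{-D}$ on $\R\times(-\infty,0)$ with
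$$D_t\le0,\qquad|D_x|\le C|t|^{-1/2},\qquad-C\le D-\log|t|\le C(1+|x||t|^{-1/2}).$$
This class is compact and invariant under scaling.

For $D\in\mathcal F$, the function $v=-D_t$ solves $v_t=v_{xx}+e^{-D}v$, and it is positive by the strong maximum principle. Compactness and comparison with the heat equation give $ce^{-Cx^2/|t|}\le|t|v\le C$. We consider the quantity $ve^D$, familiar from \cite{FrM}. It satisfies
$$(\partial_t-\partial_x^2)(\log v+D)=(v_x/v)^2 .$$
Hence $\Psi(t)=\int(\log v+D)G\,dx$ is bounded and scale invariant, and $\Psi'=\int(v_x/v)^2G$. If $\Psi$ is constant, then $v$ and $e^{-D}=v_t/v$ are independent of $x$. In that case $D=\log|t|$ and $\Psi=0$. This applies to the scaling limits of any $D\in\mathcal F$, both at $t=-\infty$ and at $t=0$. So $\Psi\equiv0$, and $\mathcal F=\{\log|t|\}$.

\medskip\noindent\textbf{Step 4.} \emph{For some $\delta_1>0$, $g=O_*(|t|^{-\delta_1})$ and $g_x=O_*(|t|^{-1/2-\delta_1})$.}

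Let $Z$ solve $Z_t-Z_{xx}=E$ from $t=-\infty$, with $E$ cut off at $|x|\sim|t|^{3/4}$. Then $Z=\tO(|t|^{-1/2})$ and $Z_t,Z_{xx}=\tO(|t|^{-3/2})$. Set $k=(D-Z)_{xx}$, $v=-(D-Z)_t$ and $\mathsf L=\partial_t-\partial_x^2-e^{-D}$. For $|x|\le|t|^{2/3}$ we have
$$\mathsf Lk=e^{-D}(Z_{xx}-D_x^2)\le\tO(|t|^{-5/2}),\qquad\mathsf Lv=\tO(|t|^{-5/2}),$$
$$|t|k\le C,\qquad-\tO(|t|^{-3/2})\le v\le\tO(|t|^{-1}).$$
By Step 3, $|t|k\to0$ and $|t|v\to1$ where $x^2/|t|$ is bounded. For a large integer $M$, the function $Y=1+(x^2/|t|)^M$ satisfies
$$\mathsf L(Y/|t|)\ge|t|^{-2}\big(2Y-C_1\mathbf 1_{\{x^2\le C_1|t|\}}\big).$$

For $t\ge t_0$ let $q=q_0t/t_0+|t|^{-1/4}$, and let $a'=2C_1q/|t|$ with $a(t_0)=0$. Then $B=av+qY/|t|$ satisfies $\mathsf LB\ge\frac12|t|^{-9/4}\ge\mathsf Lk$ for large $|t|$. We have $k\le B$ on $|x|=|t|^{2/3}$. We also have $k\le B$ at $t=t_0$, for a value $q_0$ that tends to $0$ as $t_0\to-\infty$. In that limit the maximum principle gives $D_{xx}\le\tO(|t|^{-5/4})Y$.

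Take $\delta_1=1/(16M)$. Since $0<D\le\tO(1)$, we deduce $D_x=\tO(|t|^{-1/2-\delta_1})$ for $|x|\le|t|^{1/2+\delta_1}$. Now \eqref{mean} reads $|t|\bar g'=(1+o(1))\bar g+\tO(|t|^{-\delta_1})$, and the claim follows.

\medskip\noindent\textbf{Step 5.} \emph{The number $p$.} The function $\theta=e^D+t$ solves
$$\theta_t-\theta_{xx}=e^DE-e^{-D}\theta_x^2 .$$
By Step 4, $\theta=O_*(|t|^a)$ and $\theta_x=O_*(|t|^{a-1/2})$ with $a=1-\delta_1$. Lemma \ref{heat} replaces $a$ by $\max(2a-1,\frac12)$, so we reach $a=\frac12$ in finitely many steps. The lemma also gives $\zeta_x=O_*(|t|^{-1})$. Therefore $E,E'=O_*(|t|^{-2})$. One more application gives, after a translation in $y$,
\begin{equation}\label{exp}
\theta-px=O_*(1),\qquad\zeta=O_*(|t|^{-1}),
\end{equation}
with parabolic Lipschitz constants $O_*(|t|^{-1/2})$ and $O_*(|t|^{-3/2})$ respectively.

All of this applies to $V=V_p$. For large $s$ its nodal set is $|y|=\xi(s)$, and $D_V=2\sqrt2\xi-\log48$ solves $D_V'+p^2D_V''=1/s+\tO(s^{-2})$. Using also Lemma \ref{law} and the Harnack inequality, we obtain
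\begin{equation}\label{V}
\begin{gathered}
e^{D_V}=s+\tO(1),\qquad D_V'=1/s+\tO(s^{-2}),\qquad D_V''=\tO(s^{-2}),\\
V=1+w(y-\xi)+w(-y-\xi)+\tO(1/s),\qquad V_t\ge c/s\ \hbox{ where }|V|\le0.9 .
\end{gathered}
\end{equation}

\medskip\noindent\textbf{Step 6.} \emph{Comparison with $V$.} Define $\vartheta(x,t)$ by $D=D_V(s+\vartheta)$. By \eqref{exp} and \eqref{V}, $\vartheta=O_*(1)$, with local parabolic Lipschitz constant $O_*(|t|^{-1/2})$.

Fix $(x_0,t_0)$, and let $\widetilde V$ be the translate of $V$ in $t$ and $y$ that has the same two nodal points as $u$ over $(x_0,t_0)$. In the box $Q_2$ around them, the nodal graphs $\xi_j$ and $\tilde\xi_j$ differ by $O_*(|t|^{-3/2})$, and both solutions are $\Phi_0+O_*(|t|^{-1})$. We apply Lemma \ref{lin} to $h=u-\widetilde V$, with $J=0$. It shows that $h=O_*(|t|^{-3/2})$, and that $\xi_j-\tilde\xi_j=\pm a_j+O_*(|t|^{-5/2})$ with $a_j$ caloric. By interpolation, at $(x_0,t_0)$,
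$$\zeta_t-\zeta_{xx}=O_*(|t|^{-5/2}),\qquad D_V'(\vartheta_t-\vartheta_{xx})=D_V''(2p\vartheta_x+\vartheta_x^2)+O_*(|t|^{-5/2}).$$
Hence $\vartheta_t-\vartheta_{xx}=O_*(|t|^{-3/2})$. By Lemma \ref{heat}, $\zeta=O_*(|t|^{-3/2})$ and $\vartheta=c_0+O_*(|t|^{-1/2})$. A time translation removes $c_0$. Lemmas \ref{lin}(a) and \ref{seg}(a) then give $u-V=O_*(|t|^{-3/2})$.
\end{proof}

\section{The choice of $a_\pm$}

Let $u$ have background $V=V_p$. The translations
$$u^a(x,y,t)=u(x+a,y,t+pa),\qquad\hbox{generated by }\D=\partial_x+p\partial_t,$$
preserve $V$ and $s$. We call a quantity \emph{negligible} if it is $O(e^{-R^\delta})$ for some $\delta>0$, where $R$ is the large parameter in use.

We use the barriers of Fife and McLeod \cite{FM}. Let $v$ be a solution with $v_t\ge0$, and $v_t\ge m$ where $|v|\le0.9$. If $q(t)>0$ is small and $q'\ge-q/2$, then
\begin{equation}\label{FM}
v(\cdot,t+\tau(t))+q(t),\qquad\tau'=Cq/m,
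\end{equation}
is a supersolution with margin $q/2$. Since $f'\le1$, it remains one after adding positive multiples of $e^{\pm x+3t}$. Subsolutions are obtained in the same way. With \eqref{V} this gives \emph{finite speed}: if $u-V$ is negligible on an $x$-interval where $s$ is comparable to $S$, then a time $\tau\in[\sqrt S,o(S)]$ later it is negligible on that interval shortened by $4\tau$ at each end.

\subsection{The flat part}
We first show that $u$ follows $V$ on each vertical line until shortly before that line is cleared.

\begin{proposition}\label{part}
There are $\delta>0$ and $s_0$ such that, for all $x$ and all $s\ge s_0$,
$$u\ge V-e^{-s^\delta},\qquad\hbox{and}\qquad u\le V+e^{-s^\delta}\ \hbox{ if }\ T(x)\ge t+s^{1-\delta}.$$
\end{proposition}

We need barriers in which the layers of $V$ are displaced by a function $\sigma(x,t)$. Put
$$\Phi[\sigma]=1+w(z_+)+w(z_-),\qquad z_\pm=\frac{\pm y-\xi(s)+\sigma}{\omega},\qquad\omega=\sqrt{1+\sigma_x^2}.$$

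\begin{lemma}\label{bar}
There are small constants $c_0,c>0$ with the following property. Let $\sigma$ be a nonnegative combination of $e^{\pm\lambda x+\Lambda t}$, and let $1\le A\le\frac34\xi(S)$. Suppose that, for a fixed $\gamma>0$,
$$2\lambda^2\le\Lambda\le c/A,\qquad\lambda A\le c,\qquad S^\gamma\exp\Big(-\frac{2\sqrt2(\xi(S)-A)}{\sqrt{1+\lambda^2A^2}}\Big)\le\Lambda .$$
Let $0\le q\le S^{-5/4}$, $q'\ge-q/2$, $\tau'=CSq$ and $0\le\tau\le1$. Define
$$B^\pm=V+\Phi[\pm\sigma]-\Phi[0]\pm c_0\Lambda\sigma\pm q,$$
with $V$ and $\xi$ evaluated at time $t\pm\tau(t)$. For large $S$, in the region $\{S/2\le s\le3S,\ \sigma\le A\}$, $B^+$ is a supersolution, $B^-$ is a subsolution, and $q\le\pm(B^\pm-V)\le q+C\sigma$.
\end{lemma}

\begin{proof}
We treat $B^+$. Let $\mathcal N[v]=v_t-\Delta v-f(v)$ and $\mathsf e=w'(z_+)+w'(z_-)$. We have $\omega_x=O(\lambda^3\sigma^2)$ and $\omega_t,\omega_{xx}=O(\Lambda\lambda^2\sigma^2)$. So, apart from terms containing derivatives of $\xi$, both
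$$|\nabla z_\pm|^2-1\quad\hbox{and}\quad(\partial_t-\Delta)z_\pm-(\Lambda-\lambda^2)\sigma/\omega\quad\hbox{are}\quad O\big((1+z_\pm^2)c^2\Lambda\sigma\big).$$

Let $\phi=V-\Phi[0]=\tO(1/S)$, and subtract $\mathcal N[\Phi[0]+\phi]=0$ from $\mathcal N[\Phi[\sigma]+\phi]$. The derivatives of $\phi$ cancel. The remaining differences come from the derivatives of $\xi$, from $f(\Phi+\phi)-f(\Phi)$, and from the interaction \eqref{I}. Each is $o(\Lambda\sigma)$ by \eqref{V} and the last hypothesis on $\Lambda$. Hence
$$\mathcal N[\Phi[\sigma]+\phi]\ge\Lambda\sigma\big(\tfrac14\mathsf e-Cc^2\big).$$
By \eqref{gain}, the term $c_0\Lambda\sigma$ adds at least $c_0\Lambda\sigma(1-C\mathsf e)$. Choosing $c_0$ and then $c$ small leaves a margin $c_0\Lambda\sigma/2$.

The time shift adds at least $\tau'(V_t-C\sigma/S)$. The term $q$ adds at least $-Cq(\mathbf 1_{\{|V|\le0.9\}}+\sigma)$. Their sum is at least $-Cq\sigma$, which the margin absorbs. For the last claim, note that $\sigma$ increases $z_\pm$ unless $|z_\pm|\ge1/(\lambda^2\sigma)$. In that range the change in $w(z_\pm)$ is $O(\lambda^4\sigma^3)=O(c^2\Lambda\sigma)$.
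\end{proof}

\begin{proof}[Proof of Proposition \ref{part}]
Replacing $u$ by $u^x$, we may work at a point $(0,t_1)$ with $|t_1|\ge s_0$. Let $\delta\le\frac18$ be smaller than the exponent in \eqref{bg}. On a time interval $[-2S,-S]$ we use Lemma \ref{bar} with
$$A=\tfrac\delta2\xi(S),\qquad\lambda=S^{-1/2},\qquad\Lambda=S^{3\delta/4-1},\qquad\sigma=\frac{Ae^{\Lambda(t+2S)}\cosh\lambda x}{\cosh(\lambda(2S)^{1/2+\delta})},$$
and with $q'=-q/2$. At the final time, $\sigma+q\le e^{-cS^\delta}$ for $|x|\le S^{1/2+\delta}$. This bound provides the initial $q$ on the next dyadic interval.

Start at $t_0=2^jt_1$ with $q$ of order $|t_0|^{-5/4}$. The time shifts add up to at most $C|t_0|^{-1/4}+e^{-c|t_1|^\delta}$. Letting $j\to\infty$ gives both inequalities, with a smaller exponent, provided that the barriers bound $u$ on the lateral boundary $\{\sigma=A\}$.

For $B^-$ this holds because $u\ge u(\cdot,-2S)$, while $\xi$ changes by less than $1$ on the interval and $\Lambda\gg|\phi|+q$. This proves the lower bound. In particular, for $s\ge s_0$,
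\begin{equation}\label{slab2}
\Omega_t\subset\{|y|\le\xi(s)+1\}.
\end{equation}

For $B^+$ assume that $T(0)\ge t_1+3|t_1|^{1-\delta/8}$. Then $T(x)\ge t+|t|^{1-\delta/8}$ whenever $t\le t_1$ and $|x|\le2|t|^{1/2+\delta}$. Indeed, otherwise Lemma \ref{fast} with $H=C\log|t|$ would give $T(0)\le t+2|t|^{1-\delta/8}$.

At time $t+\frac12|t|^{1-\delta/8}$ such a vertical line contains a nodal point, and Lemma \ref{clear} gives $\varrho\ge c|t|^{1/2-\delta/16}$ there. By \eqref{curv} and \eqref{slab2}, the normal is vertical up to a negative power of $|t|$, and $d\ge2(1-\delta/8)\xi-C$. The midpoint of the gap thus has $|y|\le\delta\xi/8+C$. By Lemma \ref{law}, $1+u=\tO(|t|^{\delta/16-1/2})$ at that midpoint. Now (M1) gives $u(x,y,t)\le w(|y|-(1-\delta/3)\xi)$, which lies below $B^+$ on $\{\sigma=A\}$.
\end{proof}

\subsection{The shape of the ends}
We say that $u$ has a \emph{right tip} if $T(x)-\min(px,0)$ is unbounded below on $\{x\ge0\}$. It has a \emph{left tip} if the same is true on $\{x\le0\}$. The solution $V_p$ has neither.

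\begin{proposition}\label{tip}
Suppose that $u$ has a right tip. Let $X(t)=\sup\{x:(x,y)\in\Omega_t\}$ and $\ell=\xi(|t|)$. Then, as $t\to-\infty$,
$$X'(t)\sim-\frac\pi{2\ell},\qquad X(t)\sim\frac{\sqrt2\,\pi|t|}{\log|t|}.$$
Rescaled by $\ell$ about $(X(t),0,t)$, the nodal set converges in $C^{2,1}_{loc}$ to the grim reaper with asymptotes $y=\pm1$. Moreover
\begin{equation}\label{tail}
|u-V|\le C\ell e^{-c(X(t)-x)/\ell}+e^{-|t|^\delta}\qquad\hbox{for }0\le x\le X(t).
\end{equation}
\end{proposition}

\begin{proof}
Call $x_0$ a record point if $T\ge T(x_0)$ on $[0,x_0]$. Minimizing $T$ on long intervals gives record points with $S=px_0-T(x_0)$ arbitrarily large. Fix one. By \eqref{Tx}, $x_0\ge S^{1-\delta/8}$.

For now put $\ell=\xi(S)$, $\tau_0=2S^{1-\delta}$, $x_L=x_0-S^{1-\delta/4}$ and $t_0=T(x_0)-3\tau_0\ell^2$. For $t_0\le t\le T(x_0)$ let
$$X_0(t)=\inf\{x\ge x_0:T(x)\le t\},\qquad X_1(t)=\sup\{x:[x_L,x]\times[-\tfrac\ell2,\tfrac\ell2]\subset\Omega_t\}.$$
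Apply Proposition \ref{part} at time $t-\tau_0$, and then finite speed. As the line $x=x_0$ is clear at time $T(x_0)$, we obtain $X_0(t)\le x_0+C\tau_0\ell^2$. So $s\sim S$ throughout the argument. We also find that $u-V$ is negligible for $x_L\le x\le X_0(t)-4\tau_0$. In particular $X_0-4\tau_0\le X_1\le X_0$.

By Lemma \ref{fast}, $X_0$ decreases by at least $\ell$ in every time interval of length $C\ell^2$. So for a small $c_1>0$, the function $Z=X_1+c_1t/\ell$ decreases by more than $\ell$ over every interval of length at least $\tau_0\ell^2$. We play this against a slower barrier, as in \cite{Zl}. Call $t_1\ge t_0+\tau_0\ell^2$ \emph{admissible} if $Z(t_1)\le Z+\ell$ on $[t_0,t_1]$. An almost minimizer of $Z$ on $[t_0,t_0+2\tau_0\ell^2]$ is admissible.

Let $t_1$ be admissible, and set
$$Y(t)=X_1(t_1)-2\ell+\frac{c_1(t_1-t)}{2\ell}\le X_1(t)-\ell-\frac{c_1(t_1-t)}{2\ell}.$$
We use $B^+$ on $\{x_L\le x\le Y(t),\ t_0\le t\le t_1\}$, with $A=\frac34\ell$, $\sigma=Ae^{\lambda(x-Y(t))}$, a small constant value of $\lambda\ell$, and a negligible constant $q$. At $t=t_0$ and at $x=x_L$ we have $u\le B^+$, because $u-V$ is negligible there. At $x=Y(t)$, Lemma \ref{seg}(a) gives $1+u\le e^{-c\ell}$ for $|y|\le\frac25\ell$, while $B^+\ge1$ for $|y|\ge\frac25\ell$. Hence $u\le B^+$ in the whole region.

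Blow down at scale $\ell$ about $(X_1(t_1),0,t_1)$. The limit lies in $\{|y|\le1\}$ by \eqref{slab2}. By the barrier, its time-zero slice fills this strip asymptotically as $x\to-\infty$. It also has a boundary point with $|y|\le\frac12$. By Proposition \ref{blow} it is the grim reaper of width $2$, whose speed is $\pi/2$. Lemma \ref{clear} gives $\varrho\ge c\ell$ near it. So the nodal set converges in $C^{2,1}_{loc}$ by Lemma \ref{flat}(a), and it is a single sheet by \eqref{nostrip}.

Since $c_1<\pi/2$, it follows that $Z\le Z(t_1)$ for a while after $t_1$, and that all times in $[t_1,t_1+\ell^2]$ are admissible. By induction $T(x_0)$ is admissible. At that time the apex lies on $x=x_0$, because this line is clear and no line between it and $x=0$ was cleared earlier.

Thus $T$ is $C^1$ near $x_0$, with $T'\sim-2\ell/\pi$. The points of $[x_0,x_0+\ell]$ are then record points with larger $S$, and by iteration so is every $x\ge x_0$. This gives $S\sim|T(x)|$, and the asymptotics of $X=T^{-1}$ follow. The bound \eqref{tail} comes from the barrier for $x\ge x_L$, and from Proposition \ref{part} for $x\le x_L$.
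\end{proof}

\subsection{Uniqueness of the ends}

\begin{proposition}\label{sq}
Let $u$ and $v$ have background $V$ and a right tip. Then there is a unique $a\in\R$ such that $u-v^a$ is negligible in $\{x\ge0\}$ as $t\to-\infty$.
\end{proposition}

\begin{proof}
We use a quantitative form of the squeezing method of X.~Chen \cite{Ch}. We work at times comparable to $-S$, and put
$$\ell=\xi(S),\qquad N=\log^2\ell,\qquad q_*=e^{-S^{\delta/4}},\qquad\lambda=c_2/\ell .$$
Here $c_2$ is small, and less than half of the constants $c$ in \eqref{tail} and in Lemma \ref{seg}(a). We may assume that $\delta\le\frac18$.

Since $\D V=0$, the bound \eqref{tail} also holds for $\D v$. All comparisons take place in a window $\{x\ge X(t)-S^{\delta/2}\}$, between solutions whose tips are $O(\ell^2)$ apart. On the edge of the window, \eqref{tail} makes their differences, and $\D v$, much smaller than $q_*\ell^{-2}e^{\lambda(x-X)}$. So the edge will cause no loss.

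\medskip\noindent\textbf{Step 1.} \emph{A weight.} Let $X$ be the tip of $v$, let $K$ be large, and put
$$Y=X-K\ell,\qquad\mathcal Z=\{|v|\le0.9,\ x\ge Y-\ell\},\qquad L=\partial_t-\Delta-f'(v).$$
We construct a Lipschitz function $\Gamma$ such that, for some $k=c\ell^{-2}$,
\begin{equation}\label{Gam}
\ell^{-2}\min(1,e^{\lambda(x-X)})\le\Gamma\le1,\qquad|\D\Gamma|\le\ell^2\Gamma,\qquad L\Gamma\ge2k\Gamma-C\mathbf 1_{\mathcal Z}.
\end{equation}

By Proposition \ref{tip}, for $x\le Y+\ell$ the nodal set consists of two graphs at distance at least $\ell$. They have slope at most $\eta$ and $|\kappa|+\vv\le\eta/\ell$, where $\eta\to0$ as $K\to\infty$. Let $z$ be the signed distance to the nodal set, and let $\hat x$ be the abscissa of the nearest nodal point. For $|z|\le N$, Lemma \ref{law} gives $v=w(z)+\tO(\ell^{-2})$. Using Lemma \ref{flat}(a) and $\nabla\hat x\perp\nabla z$, we get
$$|\nabla\hat x|\le2,\qquad|\hat x_t|+|\Delta\hat x|\le C\eta/\ell,\qquad|\nabla\hat x\cdot\nabla v_y|\le C\eta\,w'(z)/\ell+\tO(\ell^{-2}).$$

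Let $\chi(z)$ be a cutoff that equals $1$ for $|z|\le N/2$ and $0$ for $|z|\ge N$. Set
$$\varphi=e^{\lambda(\chi\hat x+(1-\chi)x-Y)},\qquad G=\min(c_3\ell^{-2}\cosh z,\ \ell^{-3/2}),\qquad\Gamma_0=\varphi(\pm\chi v_y+G),$$
where $\pm$ is the sign of $y$. Since $Lv_y=0$ and $Y'\le-1/\ell$, for small $\eta$ we have
$$L(\pm\varphi\chi v_y)\ge\varphi\big(\tfrac12c_2\ell^{-2}w'(z)-\tO(\ell^{-3})\big).$$
Since $-f'(v)=2-3(1-v^2)$, we also have $L(\varphi G)\ge\varphi\big(\frac12G-Cc_3\ell^{-2}w'(z)\big)$. For small $c_3$ these inequalities give $L\Gamma_0\ge c\ell^{-2}\Gamma_0$. Note that $\Gamma_0\ge c\ell^{-3/2}\varphi$. Then \eqref{Gam} holds for the function equal to $\min(1,\Gamma_0+e^{(x-Y)/2})$ when $x\le Y$, and to $1$ when $x\ge Y$.

\medskip\noindent\textbf{Step 2.} \emph{Barriers.} On $\mathcal Z$ we have $\D v\ge c$, by the convergence to the grim reaper. Also $L\D v=0$ and $|\D v|\le C\ell^3\Gamma$. The maximum principle outside $\mathcal Z$, started a time $S$ earlier, gives $\D v\ge-q_*\Gamma$.

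Let $q=q_*+q_0e^{-k(t-t_0)}$ with $q_0\le\ell^{-10}$. By \eqref{Gam},
\begin{equation}\label{shift}
v^{a(t)}\pm q\,\Gamma^{a(t)},\qquad a'=\pm Cq,
\end{equation}
are a supersolution and a subsolution. The total change of $a$ is at most $C\ell^2q_0+CSq_*$, and $q\le2q_*$ after a time $S^{\delta/2}$. We say that $u$ is \emph{trapped} by $(a,b)$ if
$$v^a-2q_*\Gamma^a\le u\le v^b+2q_*\Gamma^b .$$
A trap persists up to a drift $O(Sq_*)$ of $a$ and $b$.

Choose $a_0=o(S)$ so that the tips of $u$ and $v^{a_0}$ coincide at time $-3S$. At that time $u$ lies between the functions \eqref{shift} with $a=a_0\pm\ell^2$ and $q_0=\ell^{-10}$. To check each inequality, split the plane at the midpoint of the two tips involved. Use \eqref{tail} and Proposition \ref{part} on the left, and Lemma \ref{seg}(a) on the right. Shortly afterwards $u$ is therefore trapped with $b-a\le3\ell^2$.

\medskip\noindent\textbf{Step 3.} \emph{Contraction.} Suppose that $u$ is trapped and that $\omega=\min(1,b-a)\ge\sqrt{q_*}$. The zeros of $v^a$ and $v^b$ on the positive $x$-axis are at least $c\omega$ apart, so $|u|\ge c\omega$ at one of them. Say that it is the zero of $v^b$; the other case is symmetric. The function $h=v^b+2q_*\Gamma^b-u\ge0$ satisfies
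$$h_t-\Delta h\ge\big(f'(v^b)-Ch-Cq_*\big)h .$$
By the Harnack inequality, $h\ge c\omega$ on a unit disc at the apex one unit of time later.

We carry this bound along the nodal curve of $v^b$ in steps of length $n=\ell^{1/5}$. In a square of side $4n$ centered on the curve, and during a time $n^2$, $v^b$ is within $Cn^2/\ell=o(n^{-2})$ of a static layer. Consider the Dirichlet heat kernel in this square of the linearization at that layer. It is a product of two one-dimensional kernels. At time $n^2$ the tangential factor is at least $c/n$ up to distance $n$. The normal factor is at least $c$ near the layer, because its lowest eigenvalue is exponentially small.

Hence a bound $h\ge g$ with $g\le1/\ell$, on a unit disc centered on the curve, gives $h\ge cg/n$ a time $n^2$ later on every such disc within distance $n$. We take $C\ell N/n$ steps, during which the tip moves by $o(\ell)$. We then move a distance $N$ away from the curve, at the cost of a factor $e^{-CN}$. We obtain
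$$h\ge\omega e^{-\ell^{0.9}}\qquad\hbox{in }\{|z|\le N,\ x\ge X-\ell N\},$$
where $z$ and $X$ now refer to $v^b$.

Outside this set $|\D v^b|\le\ell^{-20}\Gamma^b$, by the choice of $c_2$. So with $\epsilon=c\omega e^{-\ell^{0.9}}$ we have, in the whole window,
$$u\le v^{b-\epsilon}+C(\epsilon\ell^{-20}+q_*)\Gamma^{b-\epsilon}.$$
Restarting \eqref{shift} from here loses at most $\epsilon/2$. Thus in time $2S^{\delta/2}$ the width $b-a$ drops by at least $c\omega e^{-\ell^{0.9}}=\omega S^{-o(1)}$.

After $S^\delta$ repetitions the width is at most $\sqrt{q_*}$. Hence there is $a(S)$ such that $|u-v^{a(S)}|\le C\sqrt{q_*}$ for $x\ge0$ and $-2S\le t\le-S$. Comparing tips at time $-2S$ gives $|a(2S)-a(S)|\le C\sqrt{q_*}$. So $a(2^j)$ converges, and its limit has the required property. It is unique because the tips of $v^a$ and $v^{a'}$ are $|a-a'|+o(1)$ apart.
\end{proof}

\section{The proof of Theorem \ref{main}}

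It remains to show that the background and the ends determine the solution, and that they can be prescribed.

\begin{lemma}\label{uniq}
Let $u$ and $v$ have background $V_p$. Suppose that on each side either neither has a tip, or both do and $u-v$ is negligible in that half-plane. Then $u=v$.
\end{lemma}

\begin{proof}
We may assume that $p\ge0$. Fix any $K$. By Propositions \ref{part} and \ref{tip}, the nodal points of $v$ with $|x|\le K|t|$ lie within $C\log^2|t|$ of points where $v_t\ge c/|t|$. Here we use that the lines $x=\mathrm{const}$ are clear for $s\le-C$, by \eqref{slab2}, Proposition \ref{reg} and Lemma \ref{clear}. A Harnack chain gives
\begin{equation}\label{vt}
v_t\ge e^{-\log^3|t|}\qquad\hbox{where }|v|\le0.9,\ |x|\le K|t|,\ |t|\gg1 .
\end{equation}

Suppose first that $p=0$ or that there are left tips. Then $u-v$ is negligible for $|x|\le K|t|$. Use \eqref{FM} on $|x|\le10S$ from time $-S$, with $q'=-q/2$ and $q(-S)$ negligible, and add $2e^{\pm x-10S+3(t+S)}$. At time $-S/10$ the shift is negligible and $q\le e^{-2S/5}$. From then on keep the shift fixed and let $q'=q$. Letting $S\to\infty$ gives $u\le v$, and by symmetry $u=v$.

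Now let $p>0$, with no left tips. Both solutions are within $e^{-s^\delta}$ of $V$ for $x\le0$ and $s\ge s_0$, but they might differ near the vertex of the wave. Let $\mathcal Z=\{|s|,|y|\le M,\ t\le t_1\}$, with $M$ and $|t_1|$ large. We claim that for $\tau_1\ge0$
\begin{equation}\label{ext}
u\le v(\cdot,t+\tau_1)\hbox{ in }\mathcal Z\quad\Longrightarrow\quad u\le v(\cdot,t+\tau_1)\hbox{ everywhere.}
\end{equation}

Let $B$ be the barrier used above, now built on $v(\cdot,t+\tau_1)$. Where $h=u-B$ is positive, it satisfies $h_t-\Delta h\le bh-q/2$, with $b$ a value of $f'$ between $v$ and $u$. Take small constants $0<\mu\ll\lambda$. By \eqref{V} and \eqref{gain}, the function
$$\Gamma_0=e^{-\lambda s}\big(w'(y-\xi)+w'(-y-\xi)+\mu\big)$$
satisfies $(\partial_t-\Delta-b)\Gamma_0\ge k\Gamma_0$ for $x\le0$ and $s\ge s_1$, for some $s_1$ and some $k\in(0,\lambda)$. Let $\Gamma=\min(1,e^{\lambda s_1}\Gamma_0/\mu)$ for $s\ge s_1$, and $\Gamma=1$ otherwise. If $M$ is large, $\Gamma$ satisfies the same inequality in $\{x\le0\}\setminus\mathcal Z$. Indeed $u,v\ge0.9$ at the points of this set where $\Gamma=1$.

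At time $-S$, the difference $u-v$ is negligible where $s\ge\sqrt S$. So we may assume that $h\le e^{\sqrt S}\Gamma$ then. For $x\ge0$ we have $e^{\sqrt S-k(t+S)}\Gamma=o(e^{-kS/2})$, so the error of this function there is absorbed by adding the constant $e^{-kS/2}$ to $q$. The maximum principle gives $h\le e^{\sqrt S-k(t+S)}\Gamma$ up to time $-kS/4$. At that time this term and $q$ are at most $e^{-kS/3}$. We let them grow like $e^t$ and send $S\to\infty$, as before. This proves \eqref{ext}.

The hypothesis of \eqref{ext} holds for large $\tau_1$, since $u\le1-c$ in $\mathcal Z$ by (M1). Let $\tau_1$ be the least admissible value, and suppose that $\tau_1>0$. Then $v(\cdot,t+\tau_1)-u$ is nonnegative and has infimum zero in $\mathcal Z$. On the layers of $V$, for a large fixed $s$, it is at least $c\tau_1/s$. This contradicts the Harnack inequality. Hence $u\le v$, and again $u=v$.
\end{proof}

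\begin{lemma}\label{half}
For each $p$ there is a monotone transition $H_p^+\ge V_p$, even in $y$, with background $V_p$, a right tip and no left tip.
\end{lemma}

\begin{proof}
Let $u_n\in\M$ have datum $\max(V,w(x-a_n))$ at time $-n$. Fix $t_1$ with $V(0,0,t_1)<0$. By continuity we can choose $a_n$ so that $u_n(0,0,t_1)=0$. Since $u_n\ge V$, Lemma \ref{fast} gives $a_n\ge cn/\log n$. In particular the datum equals $V$ for $|x|\le n^{3/4}$.

The proof of the upper bound in Proposition \ref{part} now applies to $u_n$ at $x=0$, starting from time $-n$. It uses Sections 2 and 3 only at times at least $\frac12|t|^{1-\delta/8}$ later than $t\ge-n$, so the conditions on $t_*$ are met. Hence $u_n-V$ is negligible on $\{x=0\}$, uniformly in $n$.

A limit $H$ of $u_n$ satisfies $H\ge V$, $H\ne V$ and $H(0,0,t)\to-1$ as $t\to-\infty$. So it is a collapsed monotone transition. The inequality $H\ge V$ and \eqref{exp} show that it has the same axis and the same $p$ as $V$. The estimate on $\{x=0\}$ shows that its background is $V$ itself.

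Let $p_+=\max(p,0)$. By comparison, $u_n(x+a,y,t+p_+a)\ge u_n(x,y,t)$ for $a\ge0$. Thus $T(x)\ge T(0)+p_+x$ for $x\le0$, and $H$ has no left tip. Since $H\neq V$, Lemma \ref{uniq} shows that it has a right tip.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $H_p^-(x,y,t)=H^+_{-p}(-x,y,t)$. Define $U[p,\infty,\infty]=V_p$ and
$$U_+=U[p,\infty,a_+]=(H_p^+)^{-a_+},\qquad U_-=U[p,a_-,\infty]=(H_p^-)^{a_-}.$$
If both $a_\pm$ are finite, let $U=U[p,a_-,a_+]$ be the increasing limit of the solutions with datum $\max(U_-,U_+)$ at time $-n$. It is even in $y$ and nondecreasing in $t$.

Let $v=\chi U_++(1-\chi)U_-$, where $\chi(x)$ goes from $0$ to $1$ in $[-1,1]$. By Propositions \ref{part} and \ref{tip}, $v$ solves \eqref{ac} and equals $\max(U_-,U_+)$, both up to negligible errors. It also satisfies $v_t\ge0$ and \eqref{vt}. The barrier \eqref{FM}, with $q=e^{-|t|^\delta}$ for small $\delta$ and $\tau(-\infty)=0$, shows that $U-v$ is negligible. So $U$ is a monotone transition with background $V_p$, and it has the tips of $U_-$ and $U_+$. Properties (ii) and (iii) follow from Propositions \ref{part} and \ref{tip}.

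Let $u$ be any monotone transition. If its blow-down is a circle, the multiplicity is one by Proposition \ref{blow}. Then $u$ is a translate of the solution of \cite{DG2}, by \cite[Theorems 2.11, 2.12 and \S9]{WW}. Otherwise $u$ is collapsed by Lemma \ref{unit}, and by Proposition \ref{back} we may assume that it has background $V_p$. On a side with no tip we set $a_\pm=\infty$. On a side with a tip, Proposition \ref{sq} gives a unique $a_\pm$ for which $u-U_\pm$ is negligible there. By Lemma \ref{uniq}, $u=U[p,a_-,a_+]$. This proves (i).

Finally, by \eqref{bg} and \eqref{V}, a congruence between two members of the family preserves the $x$-axis and carries one background onto the other. It is therefore composed of the reflections in the coordinate axes and a translation $u\mapsto u^{-b}$. By Lemma \ref{uniq} these act on the parameters as stated. Since $p$ and $a_\pm$ are determined by the solution, (iv) follows.
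\end{proof}

\end{document}
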